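\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\F}{\mathrm{F}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Uncountably many amenable groups of type $\FP_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Leary showed that groups of type $\FP_2$, unlike finitely presented groups, are uncountable in number. We prove that this already happens among elementary amenable groups: for every $n\geq 2$, there are continuum many quasi-isometry classes of (locally finite)-by-metabelian groups of type $\FP_n$. The main tool is a gluing theorem for the classifying spaces of Boolean powers of a group whose low-degree homology vanishes.
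\end{abstract}

\section{Introduction}
A group $G$ is of type $\F_n$ if it has a classifying space with finite $n$-skeleton. It is of type $\FP_n$ if the trivial $\bZ G$-module $\bZ$ has a free resolution which is finitely generated in degrees at most $n$. Type $\F_2$ means finitely presented, and there is an implication
\begin{equation}\label{implication}
\F_n\ \Longrightarrow\ \FP_n.
\end{equation}
Whether (\ref{implication}) can be reversed for $n=2$ is a question going back to Bieri--Strebel \cite{BS78}, who proved that it can for metabelian groups \cite{BS80}. In general it cannot, by the work of Bestvina--Brady \cite{BB}.

The gap between the two conditions turned out to be very large. There are only countably many finitely presented groups, whereas Leary \cite{Leary} constructed $2^{\aleph_0}$ groups which are of type $\FP_n$ for all $n$. Kropholler--Leary--Soroko \cite{KLS} showed that these fall into $2^{\aleph_0}$ quasi-isometry classes. Further uncountable families of groups of type $\FP_2$ are due to Kropholler--Vigolo \cite{KV} and Brown--Leary \cite{BL}. Moreover, every countable group embeds in a group of type $\FP_2$ by Leary \cite{Leary2}, and in a group of type $\FP_n$ by Bartholdi--Mikhailov \cite{BM}. These constructions use cube complexes, small cancellation or amalgamated products. As far as we know, every uncountable family obtained so far consists of groups with nonabelian free subgroups.

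The known results for amenable groups point the other way. There are $2^{\aleph_0}$ quasi-isometry classes of finitely generated soluble groups \cite{CT,MOW}, but only countably many soluble groups are of type $\FP_2$ (see Remark \ref{sharp}). Every elementary amenable group of type $\FP_\infty$ is finitely presented \cite{KMN}. This leaves open the amenable case of the problem solved by Leary: {\em are there uncountably many amenable groups of type $\FP_2$?} We do not know a printed source for the question in exactly this form. In this paper we answer it affirmatively, for every finite $n$ in place of $2$.

We fix an integer $n\geq 2$ throughout. Our main result is as follows.
\begin{theorem}[Theorem \ref{main}, Proposition \ref{presentation}, Proposition \ref{word}, Corollary \ref{qi}]\label{thm: count}
There is a family of groups $\Gamma_T$, indexed by the subsets $T\subset\{3,4,5,\dots\}$, with the following properties.
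\begin{enumerate}
\item Each $\Gamma_T$ is (locally finite)-by-metabelian, hence elementary amenable.
\item Each $\Gamma_T$ is of type $\FP_n$ and is not of type $\FP_{n+1}$.
\item $\Gamma_T$ is finitely presented if and only if $T$ is finite.
\item The word problem of $\Gamma_T$ is Turing equivalent to $T$, and $\Gamma_T$ embeds in a finitely presented group if and only if $T$ is recursively enumerable.
\item The groups $\Gamma_T$ fall into $2^{\aleph_0}$ quasi-isometry classes.
\end{enumerate}
\end{theorem}
By the two facts recalled above, elementary amenable groups cannot be replaced here by soluble groups, and $n$ cannot be replaced by $\infty$.

All the groups $\Gamma_T$ are quotients of one group. Let $\cH$ be the Houghton group on $n+1$ rays, which permutes a countable set $\Omega$, and let $X$ be the Cantor set of all graphs with vertex set $\Omega$. We say that a group is {\em $m$-acyclic} if its integral homology vanishes in degrees $1,\dots,m$. We will construct a group $\Lambda$ with a normal subgroup $S$ which is locally finite, simple and $n$-acyclic. For a closed $\cH$-invariant subset $Y\subset X$, we set
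\begin{equation}
\Gamma_Y:=C(Y,S)\rtimes(\Lambda\times\cH),
\end{equation}
where the {\em Boolean power} $C(Y,S)$ is the group of locally constant maps $Y\rightarrow S$. Theorem \ref{thm: count} is deduced from the next statement, by letting $Y$ consist of the graphs with no induced cycle whose length lies in $T$.
\begin{theorem}[Theorem \ref{main}]\label{thm: all}
The group $\Gamma_X$ is of type $\F_n$. For every closed $\cH$-invariant subset $Y\subset X$, the group $\Gamma_Y$ is of type $\FP_n$.
\end{theorem}

The second assertion follows from the first, because the kernel of $\Gamma_X\rightarrow\Gamma_Y$ is $n$-acyclic whatever $Y$ is. Leary's family also comes from killing an arbitrary collection of acyclic subgroups \cite{Leary}. The difficulty is to find an amenable group of type $\F_n$ which has enough acyclic normal subgroups.

To prove the first assertion, we glue $C(X,S)$ from the subgroups of functions which depend on a bounded number of edges. The group $\cH$ permutes these pieces with finitely many orbits. Houghton groups play the same role in the work of Bartholdi--Cornulier--Kochloukova \cite{BCK} and Kropholler--Martino \cite{KM} on wreath products. A wreath product is generated by commuting copies of one group, and the gluing there takes place in a polyhedral product. For a Boolean power we need the following replacement. For a finite set $I$ and $A\subset I$, let $N_A$ be the group of maps $\{0,1\}^I\rightarrow S$ which depend only on the coordinates in $A$.
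\begin{theorem}[Theorem \ref{glue}]\label{thm: glue}
Let $q\geq0$, and let $S$ be any $(q+1)$-acyclic group. If $|I|\geq 2^{q+1}$, the natural map
\begin{equation}
\hocolim_{A\subsetneq I}BN_A\longrightarrow BN_I
\end{equation}
is $(q+1)$-connected.
\end{theorem}
We prove this in the equivalent language of coset posets, as in Abels--Holz \cite{AH}. The case $q=0$ is the familiar fact that a direct power of a perfect group is generated by logarithmically many copies of that group (compare Wiegold \cite{Wiegold}). For larger $q$, we split off one coordinate. This identifies the first possibly nonzero homology group of the fibre with a group of coinvariants, which can then be computed with trivial coefficients.

Here is the plan of the paper. Sections 2 and 3 collect what we need about finiteness properties and about coset posets. In Section 4, we construct $S$ and $\Lambda$. In Section 5, we define $\Gamma_Y$ and state the main theorem. Section 6 contains the proof of Theorem \ref{thm: glue}, and Section 7 that of Theorem \ref{thm: all}. In Section 8, we study the groups $\Gamma_T$ and finish the proof of Theorem \ref{thm: count}.

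\section{Preliminaries on finiteness properties}
Our general references are \cite{Brownbook,Geoghegan}. Homology has integer coefficients unless other coefficients are displayed, and $\bN$ contains $0$.

\subsection{Types $\F_n$ and $\FP_n$}
\begin{proposition}[{\cite{Brown}, \cite[Theorem 7.3.1]{Geoghegan}}]\label{Browncriterion}
Let a group $G$ act on a poset whose order complex is $(n-1)$-connected. If there are finitely many orbits of simplices, and the stabilizer of each simplex is of type $\F_n$, then $G$ is of type $\F_n$.
\end{proposition}
Type $\F_n$ is invariant under commensurability, and is preserved by finite direct products and by ascending HNN extensions. A retract of a group of type $\FP_m$ is of type $\FP_m$ (see \cite[Section 3]{Leary}). By the K\"unneth formula, a finite direct product of $m$-acyclic groups is $m$-acyclic. So is a directed union of $m$-acyclic groups. We also use the following well-known observation.

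\begin{lemma}\label{quotient}
If $G$ is of type $\FP_n$ and $K$ is an $(n-1)$-acyclic normal subgroup, then $G/K$ is of type $\FP_n$.
\end{lemma}
\begin{proof}
Take a free resolution $F_\bullet\rightarrow\bZ$ over $\bZ G$ with $F_0,\dots,F_n$ finitely generated. The complex of coinvariants $(F_\bullet)_K$ consists of free $\bZ[G/K]$-modules, and its homology is $H_*(K)$. Hence
\begin{equation}
(F_n)_K\rightarrow\cdots\rightarrow(F_0)_K\rightarrow\bZ\rightarrow0
\end{equation}
is an exact sequence of finitely generated modules.
\end{proof}

\subsection{Houghton groups}
We set $\Omega:=\{0,\dots,n\}\times\bN$. The {\em Houghton group} $\cH$ consists of the permutations $h$ of $\Omega$ for which there are integers $\tau_0,\dots,\tau_n$ with $h(i,a)=(i,a+\tau_i)$ for all $i$ and all large $a$. Then $\sum\tau_i=0$, and there is an exact sequence
\begin{equation}
1\rightarrow\Sigma\rightarrow\cH\rightarrow\bZ^n\rightarrow1,
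\end{equation}
where $\Sigma$ is the group of finitely supported permutations of $\Omega$.

\begin{theorem}[{\cite[Section 5]{Brown}}]\label{Houghton}
The group $\cH$ is of type $\F_n$ and is not of type $\FP_{n+1}$.
\end{theorem}

The pointwise stabilizer in $\cH$ of a finite subset of $\Omega$ is isomorphic to $\cH$, as one sees by renumbering the remaining points of each ray. Since $\Sigma\subset\cH$, the group $\cH$ is transitive on $k$-tuples of distinct points for every $k$.

\section{Preliminaries on coset posets}
\subsection{Homotopy of posets}
We identify a poset with its order complex. A space is $(-1)$-connected if it is nonempty. We use three standard facts, for which we refer to \cite[Section 1]{Quillen} and \cite[Section 10]{Bjorner}.

\begin{proposition}\label{posettools}
\begin{enumerate}
\item Let $f\colon P\rightarrow P$ be order-preserving, with $f(x)\geq x$ for all $x$. Then $f\colon P\rightarrow f(P)$ and the inclusion $f(P)\subset P$ are mutually inverse homotopy equivalences.
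\item The order complex of $P\times P'$ is the product of the order complexes, and $(P\times P')_{<(x,x')}$ is homeomorphic to the join $P_{<x}*P'_{<x'}$.
\item If a finite simplicial complex is covered by subcomplexes all of whose nonempty intersections are contractible, then it is homotopy equivalent to the nerve of the covering.
\end{enumerate}
\end{proposition}
Recall also that the join of a $(q-1)$-connected complex with a nonempty complex is $q$-connected.

\begin{lemma}\label{Morse}
Let $P$ be a poset with a strictly increasing function $P\rightarrow\bN$, and let $Q\subset P$ be closed downwards. If $P_{<x}$ is $q$-connected for each $x\in P\setminus Q$, where $q\geq0$, then the pair $(P,Q)$ is $(q+1)$-connected.
\end{lemma}
\begin{proof}
Add the elements of $P\setminus Q$ to $Q$ in increasing order of the value of the function. Adding $x$ attaches a cone on $P_{<x}$. Up to homotopy, this attaches cells of dimension at least $q+2$.
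\end{proof}

\subsection{Coset posets}\label{cosetposet}
Let $E$ be a set. An {\em $E$-filtration} of a group $N$ is a family of subgroups $N_A$, indexed by the finite subsets $A\subset E$, such that $N_A\subset N_B$ for $A\subset B$ and $N=\bigcup_AN_A$.

\begin{definition}
The {\em coset poset} $D$ of an $E$-filtration consists of the pairs $(A,gN_A)$ with $A\subset E$ finite and $g\in N$, ordered by inclusion in both entries. For a finite set $I\subset E$, we set
\begin{equation}
\partial(I):=D_{<(I,N_I)}=\{(A,gN_A)\mid A\subsetneq I,\ g\in N_I\}.
\end{equation}
\end{definition}
The group $N$ acts on $D$ by left multiplication, and $g$ carries $\partial(A)$ isomorphically onto $D_{<(A,gN_A)}$. The poset $D$ is directed, hence contractible. A simplex of $D$ is determined by a chain $A_0\subsetneq\dots\subsetneq A_p$ and a coset of $N_{A_0}$. Therefore the $N$-orbits of simplices correspond to the chains, and each orbit contains a unique simplex all of whose cosets are trivial. Its stabilizer in $N$ is $N_{A_0}$.

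\begin{proposition}\label{criterion}
Let a group $\Pi$ act on $E$, and on $N$ by automorphisms, so that $\pi(N_A)=N_{\pi A}$ for all $\pi$ and $A$. Write $\Pi_{(B)}$ for the pointwise stabilizer of $B\subset E$. Assume the following.
\begin{enumerate}
\item For each $k$, the group $\Pi$ has finitely many orbits on $k$-element subsets of $E$.
\item For all finite sets $A\subset B\subset E$, the group $N_A\rtimes\Pi_{(B)}$ is of type $\F_n$.
\item There exists $k$ such that $\partial(I)$ is $(n-1)$-connected whenever $|I|>k$.
\end{enumerate}
Then $N\rtimes\Pi$ is of type $\F_n$.
\end{proposition}
\begin{proof}
Take $k$ as in (iii), and let $D_k\subset D$ consist of the pairs $(A,gN_A)$ with $|A|\leq k$. By Lemma \ref{Morse}, the pair $(D,D_k)$ is $n$-connected. Hence $D_k$ is $(n-1)$-connected. The group $N\rtimes\Pi$ acts on $D_k$ by
\begin{equation}
(g,\pi)\cdot(A,hN_A)=(\pi A,\ g\,\pi(h)N_{\pi A}).
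\end{equation}
By (i), there are finitely many orbits of simplices. The stabilizer of the simplex with chain $A_0\subsetneq\dots\subsetneq A_p$ and trivial cosets consists of the pairs $(g,\pi)$ with $g\in N_{A_0}$ and $\pi A_j=A_j$ for all $j$. It contains $N_{A_0}\rtimes\Pi_{(A_p)}$ with finite index, so it is of type $\F_n$ by (ii). Now Proposition \ref{Browncriterion} applies.
\end{proof}

\section{The coefficient group}\label{coefficient}
We set $\ell:=(2n+1)!$ and $\Xi:=\{0,\dots,n\}\times[0,\infty)$. For $k\in\bZ$, let $\Omega_k$ be the set of intervals
\begin{equation}
\{i\}\times\big[a\ell^{-k},(a+1)\ell^{-k}\big),\qquad (i,a)\in\Omega.
\end{equation}
These intervals partition $\Xi$. By moving them with translations, we obtain copies $\Sigma_k\subset\cH_k$ of $\Sigma\subset\cH$ in the group of bijections of $\Xi$. Subdividing the intervals gives $\Sigma_k\subset\Sigma_{k+1}$ and $\cH_k\subset\cH_{k+1}$. The dilation $t(i,x):=(i,\ell x)$ satisfies $t\Sigma_kt^{-1}=\Sigma_{k-1}$ and $t\cH_kt^{-1}=\cH_{k-1}$.

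\begin{definition}
We set
\begin{equation}
S:=\bigcup_{k\in\bZ}\Sigma_k,\qquad\Lambda:=\Big(\bigcup_{k\in\bZ}\cH_k\Big)\rtimes\langle t\rangle.
\end{equation}
\end{definition}
The group $S$ is locally finite and normal in $\Lambda$, and
\begin{equation}\label{Lambdaquotient}
\Lambda/S\cong\bZ[1/\ell]^n\rtimes\bZ.
\end{equation}
Since $\ell$ is even, $\Sigma_k$ acts on $\Omega_{k+1}$ by even permutations. Thus $S$ is an increasing union of finitary alternating groups. In particular, it is simple and perfect.

The proof of the next proposition is a variant of the acyclicity argument of Baumslag--Dyer--Heller \cite{BDH}. It uses Nakaoka's theorem \cite{Nakaoka} that $H_j(\Sym(a))\rightarrow H_j(\Sym(a+1))$ is an isomorphism for $a>2j$.

\begin{proposition}\label{acyclic}
The group $S$ is $n$-acyclic.
\end{proposition}
\begin{proof}
Let $1\leq j\leq n$. By Nakaoka's theorem, $H_j(\Sigma)\cong H_j(\Sym(2j+1))$, and this group is annihilated by $(2j+1)!$. Passing to the union, we get
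\begin{equation}\label{torsion}
\ell\cdot H_j(S)=0.
\end{equation}

For $c=0,\dots,\ell-1$, define an injection $\iota_c\colon\Xi\rightarrow\Xi$ by
\begin{equation}
\iota_c(i,a+u):=(i,\ell a+c+u),\qquad a\in\bN,\ 0\leq u<1.
\end{equation}
The images of the $\iota_c$ partition $\Xi$. For $k\geq0$, each $\iota_c$ translates every interval of $\Omega_k$ onto an interval of $\Omega_k$. Hence there is a homomorphism $\mu\colon S^\ell\rightarrow S$ determined by
\begin{equation}
\mu(s_0,\dots,s_{\ell-1})\circ\iota_c=\iota_c\circ s_c.
\end{equation}
Write $\mu_c\colon S\rightarrow S$ for its restriction to the $c$-th factor, $\Delta\colon S\rightarrow S^\ell$ for the diagonal, and $\theta$ for the automorphism $s\mapsto tst^{-1}$ of $S$.

Let $G\subset\Sigma_k$ be a finite subgroup, where $k\geq0$. A homomorphism $G\rightarrow\Sigma_k$ is determined, up to conjugation in $\Sigma_k$, by the isomorphism class of the finite $G$-set of those intervals in $\Omega_k$ which are not fixed by all of $G$. Let $W$ be this $G$-set for the inclusion. For $\mu_c|_G$ we obtain $W$ again. For both $\mu\Delta|_G$ and $\theta|_G$ we obtain the disjoint union of $\ell$ copies of $W$. Every homology class of $S$ comes from such a subgroup $G$, and inner automorphisms act trivially on homology. Therefore
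\begin{equation}\label{induced}
(\mu_c)_*=\mathrm{id},\qquad(\mu\Delta)_*=\theta_*\qquad\text{on }H_*(S).
\end{equation}

We now argue by induction on $j$. If $S$ is $(j-1)$-acyclic, the K\"unneth formula shows that $H_j(S^\ell)$ is the direct sum of the groups $H_j(S)$ of the factors. Hence $(\mu\Delta)_*=\sum_c(\mu_c)_*$ on $H_j(S)$. By (\ref{induced}) and (\ref{torsion}), the automorphism $\theta_*$ of $H_j(S)$ equals $\ell\cdot\mathrm{id}=0$. Thus $H_j(S)=0$.
\end{proof}

In the next two statements, $\cH$ and $\Lambda$ act on direct powers of $\Sigma$ and $S$ by conjugation in each coordinate. The lemma also follows from the theorem of Cox--Kropholler--Martino \cite{CKM} on subgroups of Houghton groups of full Hirsch length. We include a short proof. It involves the higher-dimensional chessboard complexes of \cite{BLVZ}, which we handle by a covering with stars, in the spirit of Belk--Forrest \cite{BF}.

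\begin{lemma}\label{powerHoughton}
For every $m\geq1$, the group $\Sigma^m\rtimes\cH$ is of type $\F_n$.
\end{lemma}
\begin{proof}
We apply Proposition \ref{criterion} with $E=\Omega$, $\Pi=\cH$ and $N_A=\Sym(A)^m$. Condition (i) is clear. The group in (ii) is the direct product of a finite group and a copy of $\cH$, so (ii) holds by Theorem \ref{Houghton}.

To check (iii), let $I\subset\Omega$ be a finite set with $|I|>(m+1)n$. The maximal elements of $\partial(I)$ are the pairs $(I\setminus\{a\},gN_{I\setminus\{a\}})$, where $g=(g_1,\dots,g_m)\in N_I$. They correspond bijectively to the tuples $(a,g_1(a),\dots,g_m(a))\in I^{m+1}$. We cover $\partial(I)$ by the subposets $\partial(I)_{\leq x}$ with $x$ maximal.

Take distinct maximal elements, with first coordinates $a_1,\dots,a_p$. The corresponding subposets meet if and only if the cosets have a common element $h$. This happens if and only if any two of the tuples differ in every coordinate. In that case the intersection has the greatest element $(A,hN_A)$, where $A=I\setminus\{a_1,\dots,a_p\}$. By Proposition \ref{posettools} (iii), $\partial(I)$ is homotopy equivalent to the flag complex $L$ with vertex set $I^{m+1}$, in which two vertices are adjacent when they differ in every coordinate.

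The vertices $v_a:=(a,\dots,a)$ of $L$ are pairwise adjacent. Since $L$ is flag, the intersection of the closed stars of any nonempty set of these vertices is a cone, with any vertex of the set as apex. Hence the union $L'$ of all these stars is contractible. A simplex of dimension at most $n-1$ involves at most $(m+1)n$ elements of $I$, so it lies in the star of some $v_a$. Thus $L'$ contains the $(n-1)$-skeleton of $L$, and $L$ is $(n-1)$-connected.
\end{proof}

\begin{corollary}\label{powerS}
For every $m\geq1$, the group $S^m\rtimes\Lambda$ is of type $\F_n$.
\end{corollary}
\begin{proof}
Put $B_k:=\Sigma_k^m\rtimes\cH_k$. Then $S^m\rtimes\Lambda=(\bigcup_kB_k)\rtimes\langle t\rangle$ and $tB_kt^{-1}=B_{k-1}\subset B_k$. So this group is an ascending HNN extension of $B_0\cong\Sigma^m\rtimes\cH$.
\end{proof}

\section{The groups $\Gamma_Y$}\label{formulation}
Let $E:=\binom{\Omega}{2}$ be the set of two-element subsets of $\Omega$, and give $X:=\{0,1\}^E$ the product topology. We regard a point of $X$ as a simple graph with vertex set $\Omega$. The group $\cH$ acts on $E$ and on $X$.

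Let $Y\subset X$ be closed and $\cH$-invariant. The locally constant maps $Y\rightarrow S$ form a group $C(Y,S)$ under pointwise multiplication. The group $\Pi:=\Lambda\times\cH$ acts on it by
\begin{equation}
\big((\lambda,h)\cdot f\big)(y):=\lambda f(h^{-1}y)\lambda^{-1}.
\end{equation}

\begin{definition}
We set $\Gamma_Y:=C(Y,S)\rtimes\Pi$.
\end{definition}

By compactness, every element of $C(Y,S)$ depends on finitely many coordinates. In particular it extends to $X$. Hence restriction gives an isomorphism
\begin{equation}\label{kernel}
\Gamma_Y\cong\Gamma_X/K_Y,\qquad K_Y:=\{f\in C(X,S)\mid f|_Y=1\}.
\end{equation}

\begin{theorem}\label{main}
The group $\Gamma_X$ is of type $\F_n$. For every closed $\cH$-invariant subset $Y\subset X$, the group $\Gamma_Y$ is (locally finite)-by-metabelian, is of type $\FP_n$, and is not of type $\FP_{n+1}$.
\end{theorem}
The proof occupies the next two sections.

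\section{Gluing description of Boolean powers}\label{section:glue}
In this section only, $S$ is an arbitrary group and $E$ is an arbitrary set. We put $N:=C(\{0,1\}^E,S)$. For a finite set $A\subset E$, let $N_A\subset N$ consist of the maps which depend only on the coordinates in $A$. This is an $E$-filtration of $N$, and $N_A$ is a direct product of $2^{|A|}$ copies of $S$.

For a clopen subset $U\subset\{0,1\}^E$, let $S_U\subset N$ be the group of maps which are constant on $U$ and equal to $1$ outside $U$. If $S$ is perfect, we have
\begin{equation}\label{commutator}
[S_U,S_{U'}]=S_{U\cap U'}.
\end{equation}

\begin{theorem}\label{glue}
Let $q\geq0$ and suppose that $S$ is $(q+1)$-acyclic. Then $\partial(I)$ is $q$-connected for every finite set $I\subset E$ with $|I|\geq2^{q+1}$.
\end{theorem}
The Borel construction of the action of $N_I$ on $\partial(I)$ is the homotopy colimit of the spaces $BN_A$ for $A\subsetneq I$. Thus $\partial(I)$ is the homotopy fibre of the map in Theorem \ref{thm: glue}, and the two theorems are equivalent.

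\begin{lemma}\label{base}
Theorem \ref{glue} holds for $q=0$.
\end{lemma}
\begin{proof}
Every element of $\partial(I)$ lies above one of the form $(\varnothing,gN_\varnothing)$. For $i\in I$ and $h\in N_{\{i\}}$, both $(\varnothing,gN_\varnothing)$ and $(\varnothing,ghN_\varnothing)$ lie below $(\{i\},gN_{\{i\}})$. The latter belongs to $\partial(I)$ because $|I|\geq2$. So it suffices to show that the groups $N_{\{i\}}$, $i\in I$, generate $N_I$.

The subgroup they generate contains $S_U$ whenever $U$ is defined by prescribing one coordinate in $I$. By (\ref{commutator}), it contains $S_U$ whenever $U$ is defined by prescribing all coordinates in $I$. These are the direct factors of $N_I$.
\end{proof}

For the rest of the section, let $q\geq1$ and assume that Theorem \ref{glue} holds for $q-1$. Let $S$ and $I$ satisfy the hypotheses for $q$. Then
\begin{equation}\label{induction}
\partial(A)\text{ is $(q-1)$-connected whenever }|A|\geq2^q.
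\end{equation}
We write $I=J\sqcup\{e\}$, so that $|J|\geq2^{q+1}-1\geq2^q$. We set
\begin{equation}
G:=N_J,\qquad M:=H_q(\partial(J)).
\end{equation}
Then $M$ is a $G$-module. Separating the two values of the coordinate $e$ identifies $N_I$ with $G\times G$. For $A\subset J$, it identifies $N_{A\cup\{e\}}$ with $N_A\times N_A$, and $N_A$ with the diagonal of this product.

Let $P\subset\partial(I)$ consist of the elements whose first entry is not $J$. If $(A,xN_A)\in P$, then $A':=A\setminus\{e\}$ is a proper subset of $J$. We therefore have an order-preserving map
\begin{equation}
\begin{split}
\phi\colon P&\rightarrow\partial(J)\times\partial(J),\\
\big(A,(g,g')N_A\big)&\mapsto\big((A',gN_{A'}),\,(A',g'N_{A'})\big).
\end{split}
\end{equation}

\begin{lemma}\label{product}
The map $\phi$ is $(q+1)$-connected. In particular, it induces isomorphisms on $\pi_j$ and on $H_j$ for $j\leq q$.
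\end{lemma}
\begin{proof}
Let $P^+\subset P$ consist of the elements whose first entry contains $e$. By Proposition \ref{posettools} (i), the map
\begin{equation}
P\rightarrow P^+,\qquad(A,xN_A)\mapsto(A\cup\{e\},xN_{A\cup\{e\}})
\end{equation}
is a homotopy equivalence. The map $\phi$ factors through it.

For an element $\big((A,gN_A),(B,g'N_B)\big)$ of $\partial(J)\times\partial(J)$, consider the conditions $A=B$ and $A\cup B\neq J$. They define subposets $Q^+\subset Q$ respectively, and $Q$ is closed downwards. The map $\phi$ sends $P^+$ isomorphically onto $Q^+$. Replacing both $A$ and $B$ by $A\cup B$, and enlarging the cosets accordingly, gives a map $Q\rightarrow Q^+$ to which Proposition \ref{posettools} (i) applies. So $\phi\colon P\rightarrow Q$ is a homotopy equivalence.

Now take an element outside $Q$. Then $A\cup B=J$. Since $A$ and $B$ are proper subsets of $J$, both are nonempty, and so are $\partial(A)$ and $\partial(B)$. Since $|J|\geq2^{q+1}-1$, one of $A$ and $B$ has at least $2^q$ elements. By Proposition \ref{posettools} (ii), the poset of elements strictly below the given one is homeomorphic to $\partial(A)*\partial(B)$. This join is $q$-connected by (\ref{induction}). Lemma \ref{Morse}, applied with the function $|A|+|B|$, shows that the pair $(\partial(J)\times\partial(J),Q)$ is $(q+1)$-connected.
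\end{proof}

\begin{lemma}\label{coinvariants}
There is an isomorphism $H_q(\partial(I))\cong M_G$. If $q=1$, the group $\pi_1(\partial(I))$ is abelian.
\end{lemma}
\begin{proof}
The elements of $\partial(I)\setminus P$ are the pairs $x=(J,(g,g')N_J)$ with $g,g'\in G$. They are maximal in $\partial(I)$. Hence $\partial(I)$ is obtained from $P$ by attaching a cone on each $L_x:=\partial(I)_{<x}\subset P$. Multiplication by $(g,g')$ identifies $\partial(J)$ with $L_x$. Under this identification, $\phi|_{L_x}$ is the map
\begin{equation}\label{attaching}
\partial(J)\rightarrow\partial(J)\times\partial(J),\qquad y\mapsto(gy,g'y).
\end{equation}

As $\partial(J)$ is $(q-1)$-connected, the homology sequence of the pair $(\partial(I),P)$ gives an exact sequence
\begin{equation}
\bigoplus_xH_q(L_x)\rightarrow H_q(P)\rightarrow H_q(\partial(I))\rightarrow0.
\end{equation}
Lemma \ref{product} and the K\"unneth formula identify $H_q(P)$ with $M\oplus M$. By (\ref{attaching}), the image of the first map is generated by the elements $(gz,g'z)$ with $g,g'\in G$ and $z\in M$. These include the diagonal. Hence $(z,z')\mapsto z-z'$ identifies the cokernel with $M/\langle gz-g'z\rangle=M_G$.

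Suppose that $q=1$. Choose a base point in the subposet $L_x$ with $g=g'=1$. By Lemma \ref{product}, we have $\pi_1(P)\cong\pi\times\pi$, where $\pi=\pi_1(\partial(J))$. Since every $L_x$ is connected, van Kampen's theorem shows that $\pi_1(\partial(I))$ is a quotient of $\pi\times\pi$. By (\ref{attaching}), the diagonal maps trivially to this quotient. The images of the two factors therefore coincide. They also commute with each other, so the quotient is abelian.
\end{proof}

\begin{lemma}\label{vanishing}
We have $M_G=0$.
\end{lemma}
\begin{proof}
Let $Z:=EG\times_G\partial(J)$. We use the two spectral sequences converging to $H_*(Z)$ \cite[Section VII.7]{Brownbook}. By the description of simplices in Section \ref{cosetposet}, the first one has
\begin{equation}
E^1_{a,b}=\bigoplus_{A_0\subsetneq\dots\subsetneq A_a\subsetneq J}H_b(N_{A_0}).
\end{equation}
Each $N_{A_0}$ is a finite direct power of $S$, so the rows $1\leq b\leq q+1$ vanish. The row $b=0$ is the chain complex of the poset of proper subsets of $J$. This poset has a least element, so it is contractible. Hence $H_q(Z)=0$.

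The second one has $E^2_{a,b}=H_a(G;H_b(\partial(J)))$. Its rows $0<b<q$ vanish by (\ref{induction}), so there is an exact sequence
\begin{equation}
H_{q+1}(G)\rightarrow M_G\rightarrow H_q(Z).
\end{equation}
The left-hand group is also zero, since $G$ is a finite direct power of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
We use induction on $q$, starting from Lemma \ref{base}. For $q\geq1$, the poset $\partial(I)$ is $(q-1)$-connected by (\ref{induction}), and $H_q(\partial(I))=0$ by Lemma \ref{coinvariants} and Lemma \ref{vanishing}. If $q\geq2$, the Hurewicz theorem gives $\pi_q(\partial(I))=0$. If $q=1$, the same holds because $\pi_1(\partial(I))$ is abelian.
\end{proof}

\section{Finiteness of $\Gamma_Y$}
We return to the notation of Section \ref{formulation}, and give $N=C(X,S)$ the $E$-filtration of Section \ref{section:glue}. The group $\Pi=\Lambda\times\cH$ acts on $E$ through its second factor, and $\pi(N_A)=N_{\pi A}$ for $\pi\in\Pi$.

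\begin{proof}[Proof of Theorem \ref{main}]
We verify the three conditions of Proposition \ref{criterion}. A set of $k$ edges has at most $2k$ endpoints, and $\cH$ is transitive on $2k$-tuples of distinct points. This gives (i).

Let $A\subset B\subset E$ be finite. The group $\cH_{(B)}$ contains the pointwise stabilizer of the endpoints of the edges in $B$ as a subgroup of finite index. Hence it is of type $\F_n$ by Theorem \ref{Houghton}. It acts trivially on $N_A$, so
\begin{equation}
N_A\rtimes\Pi_{(B)}\cong\big(S^{2^{|A|}}\rtimes\Lambda\big)\times\cH_{(B)}.
\end{equation}
Corollary \ref{powerS} now gives (ii). By Proposition \ref{acyclic} and Theorem \ref{glue}, the poset $\partial(I)$ is $(n-1)$-connected for $|I|\geq2^n$, which is (iii). Thus $\Gamma_X$ is of type $\F_n$.

Let $Y\subset X$ be closed and invariant. For a finite set $A\subset E$, the group $K_Y\cap N_A$ is a direct product of copies of $S$, one for each point of $\{0,1\}^A$ outside the image of $Y$. It is therefore $n$-acyclic, and so is the directed union $K_Y$. By (\ref{kernel}) and Lemma \ref{quotient}, the group $\Gamma_Y$ is of type $\FP_n$. It retracts onto $\cH$, so it is not of type $\FP_{n+1}$ by Theorem \ref{Houghton}.

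Finally, $C(Y,S)$ is a directed union of finite direct powers of $S$, hence is locally finite. So is the normal subgroup $C(Y,S)\rtimes(S\times\Sigma)$ of $\Gamma_Y$, as local finiteness is preserved by extensions. By (\ref{Lambdaquotient}), the quotient is the metabelian group $(\bZ[1/\ell]^n\rtimes\bZ)\times\bZ^n$.
\end{proof}

\section{Forbidden cycles}
Let $T\subset\{3,4,5,\dots\}$. We call a graph {\em $T$-free} if it has no induced cycle whose length lies in $T$. The $T$-free graphs on $\Omega$ form a closed invariant subset $Y_T\subset X$. We write $K_T:=K_{Y_T}$ and $\Gamma_T:=\Gamma_{Y_T}$.

For a finite set $V\subset\Omega$, we write $N(V):=N_{\binom V2}$ and regard its elements as functions on the set of graphs with vertex set $V$. Every element of $N$ lies in some $N(V)$.

\begin{lemma}\label{membership}
An element $f\in N(V)$ lies in $K_T$ if and only if $f(x)=1$ for every $T$-free graph $x$ on $V$.
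\end{lemma}
\begin{proof}
An induced subgraph of a $T$-free graph is $T$-free. Conversely, a $T$-free graph on $V$ extends to a point of $Y_T$ by adding isolated vertices.
\end{proof}

Fix $s\in S\setminus\{1\}$. For $c\geq3$, let $U_c\subset X$ consist of the graphs whose induced subgraph on the vertices $(0,1),\dots,(0,c)$ is the cycle through them in this order. Let $f_c\in S_{U_c}$ be the element with value $s$ on $U_c$.

\begin{lemma}\label{generators}
We have $f_c\in K_T$ if and only if $c\in T$. The group $K_T$ is the normal closure in $\Gamma_X$ of $\{f_c\mid c\in T\}$.
\end{lemma}
\begin{proof}
A cycle has no shorter induced cycle, so the first statement follows from Lemma \ref{membership}. Let $K\subset K_T$ be the normal closure in question, and let $c\in T$. Since $S$ is simple, conjugation by constant maps shows that $S_{U_c}\subset K$. Conjugation by $h\in\cH$ gives $S_{hU_c}\subset K$. By (\ref{commutator}), we then have $S_U\subset K$ for every clopen subset $U\subset hU_c$.

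By Lemma \ref{membership}, the group $K_T\cap N(V)$ is the product of the groups $S_U$, where $U$ runs over the clopen sets defined by prescribing on $V$ a graph which is not $T$-free. Each such $U$ lies in some $hU_c$ with $c\in T$, by the transitivity of $\cH$ on $c$-tuples. Hence $K=K_T$.
\end{proof}

\begin{proposition}\label{presentation}
The group $\Gamma_T$ is finitely presented if and only if $T$ is finite.
\end{proposition}
\begin{proof}
Since $\Gamma_X$ is finitely presented, $\Gamma_X/K_T$ is finitely presented if and only if $K_T$ is the normal closure of a finite set. By Lemma \ref{generators}, this holds when $T$ is finite. When $T$ is infinite, the same lemma shows that $K_T$ is the union of the normal subgroups $K_{T\cap[3,c]}$, and that this increasing sequence does not stabilize.
\end{proof}

\begin{proposition}\label{word}
The word problem of $\Gamma_T$ is Turing equivalent to $T$. The group $\Gamma_T$ embeds in a finitely presented group if and only if $T$ is recursively enumerable.
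\end{proposition}
\begin{proof}
An element of $\cH$ is specified by a translation vector and a finite table. An element of $\Lambda$ is specified by an element of some $\cH_k$ and a power of $t$. An element of $N$ is specified by a finite set $V$ and a finite table with values in $S$. In terms of these data, products, inverses and equality in $\Gamma_X$ are computable. Fix a finite generating set of $\Gamma_X$.

Given a word, we can compute the element $(f,\pi)$ which it represents, together with a set $V$ such that $f\in N(V)$. By Lemma \ref{membership}, the word is trivial in $\Gamma_T$ if and only if $\pi=1$ and each graph $x$ on $V$ with $f(x)\neq1$ has an induced cycle whose length lies in $T$. Hence the word problem is computable from $T$, and the set of trivial words is recursively enumerable if $T$ is.

Conversely, given $c$, we can find a word representing $f_c$ by running through all words. By Lemma \ref{generators}, it is trivial in $\Gamma_T$ exactly when $c\in T$. This proves the first statement. It also shows that $\Gamma_T$ is recursively presented if and only if $T$ is recursively enumerable. The second statement now follows from Higman's theorem \cite{Higman} that a finitely generated group embeds in a finitely presented group if and only if it is recursively presented.
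\end{proof}

To count quasi-isometry classes, we use a theorem of Minasyan--Osin--Witzel on the space of marked groups. Recall that the groups marked by $d$ generators correspond to the normal subgroups of the free group of rank $d$, with the topology of pointwise convergence of indicator functions.

\begin{theorem}[{\cite[Corollary 1.2]{MOW}}]\label{MOW}
A nonempty perfect subset of the space of marked groups in which the finitely presented groups are dense contains $2^{\aleph_0}$ pairwise non-quasi-isometric groups.
\end{theorem}

\begin{corollary}\label{qi}
The groups $\Gamma_T$ fall into $2^{\aleph_0}$ quasi-isometry classes.
\end{corollary}
\begin{proof}
Mark each $\Gamma_T$ by the image of a fixed finite generating set of $\Gamma_X$. By Lemma \ref{membership}, whether a given element of $\Gamma_X$ lies in $K_T$ depends only on the intersection of $T$ with a finite interval. So $T\mapsto\Gamma_T$ is a continuous map from the Cantor set of subsets of $\{3,4,5,\dots\}$ to the space of marked groups. It is injective by Lemma \ref{generators}, so its image is a Cantor set. The finite sets $T$ are dense, and they give finitely presented groups by Proposition \ref{presentation}. Thus Theorem \ref{MOW} applies.
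\end{proof}

Theorem \ref{main}, Proposition \ref{presentation}, Proposition \ref{word} and Corollary \ref{qi} together prove Theorem \ref{thm: count}.

\begin{remark}\label{sharp}
We explain the two limitations mentioned after Theorem \ref{thm: count}. A group is of type $\FP_2$ if and only if it is a quotient $P/K$ of a finitely presented group by a perfect normal subgroup \cite[Lemma 2.1]{BS78}. If $P/K$ is soluble of derived length $d$, then $P^{(d)}\subset K=K^{(d)}\subset P^{(d)}$. Thus $K=P^{(d)}$, and there are only countably many soluble groups of type $\FP_2$.

An elementary amenable group of type $\FP_\infty$ has a cocompact classifying space for proper actions, by Kropholler--Mart\'inez-P\'erez--Nucinkis \cite{KMN}. It is therefore finitely presented, so these groups are also countable in number. Our construction does not decide whether there are uncountably many amenable groups of type $\FP_\infty$ which are not elementary amenable.
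\end{remark}

\end{document}
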